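\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\far}{\mathrm{far}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Triple product central values and expansion]{Bilinear forms in triple
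product central values and an expansion theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the automorphic representations of weight $2$ and large prime
level $p$ on a definite quaternion algebra. Let $\sigma$ be any one of them
which is not a twist of a representation unramified at $p$. We evaluate, with
a power saving, the sum of the normalised central values
$L(\frac12,\pi\times\pi'\times\sigma)$ against completely arbitrary
coefficients $a(\pi)b(\pi')$. It follows that any two sets of representations
of density $p^{-c}$ are joined by a non-vanishing central value. When the
algebra has type number one, the graph of non-vanishing central values is an
expander of bounded diameter for every such $\sigma$. The proof shows that
kernels commuting with the Hecke operators do not concentrate on subgroups of
$PGL_2(\F_p)$, and then applies growth in $SL_2(\F_p)$.
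\end{abstract}
\maketitle

\section{Introduction}

Let $D$ be a definite quaternion algebra over $\Q$ of discriminant $\Delta$,
and let $G$ be the algebraic group $D^\times/\Q^\times$. For infinite
dimensional automorphic representations $\pi,\pi',\sigma$ of $G(\A)$, the
period
$$\int_{G(\Q)\backslash G(\A)}\phi(g)\phi'(g)\phi''(g)\,dg$$
can be nonzero on $\pi\otimes\pi'\otimes\sigma$ only if
$L(\frac12,\pi\times\pi'\times\sigma)\neq0$. This is one half of Jacquet's
conjecture, proved by Harris and Kudla \cite{HK}. Prasad and Schulze-Pillot
\cite{PSP} extended it to all cubic algebras. They also showed, by
globalisation, that a nonzero period can be achieved with finitely many
supercuspidal local components prescribed.

These results leave open how the non-vanishing triples are spread through the
spectrum. In this paper we prescribe the whole of $\sigma$, and we allow
\emph{arbitrary} conditions, local or global, on $\pi$ and $\pi'$.

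Fix a maximal order $\cO$ of $D$. Put $K_\ell=G(\Q_\ell)$ for $\ell\mid\Delta$,
and let $K_\ell\cong PGL_2(\Z_\ell)$ be the image of $\cO_\ell^\times$ for
$\ell\nmid\Delta$. For a large prime $p$ let $\GG=PGL_2(\F_p)$, let $K(p)$ be
the kernel of $K_p\to\GG$, and put
$$K^p=\prod_{\ell\ne p}K_\ell,\qquad
X_p=G(\Q)\backslash G(\A_f)/K^pK(p),\qquad N=|X_p|\asymp p^3 .$$
Let $\cF_p$ be the set of infinite dimensional automorphic representations
$\pi$ that contribute to $\ell^2(X_p)$, and let $V_\pi\subset\ell^2(X_p)$ be
the contribution of $\pi$. Under the Jacquet--Langlands correspondence these
are the newforms of weight $2$ and trivial character which are Steinberg at
the primes dividing $\Delta$, of depth zero at $p$, and unramified elsewhere.
The dimension $d_\pi$ of $V_\pi$ is $p-1$, $p$ or $p+1$, and the rest of
$\ell^2(X_p)$ is spanned by at most two characters. Thus
$|\cF_p|\asymp p^2$, and
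$$w(\pi)=d_\pi/N,\qquad w(\cA)=\sum_{\pi\in\cA}w(\pi)$$
is an almost uniform measure on $\cF_p$ of mass $1-O(p^{-3})$. We call
$\sigma\in\cF_p$ \emph{primitive} if $\sigma_p$ is not a twist of an
unramified representation.

For $\pi,\pi',\sigma\in\cF_p$ define
\begin{equation}\label{Lambda}
\Lambda(\pi,\pi',\sigma)=\frac{N^2}{d_\pi d_{\pi'}d_\sigma}
\sum_{\phi,\phi',\phi''}\Bigl|\sum_{z\in X_p}\phi(z)\phi'(z)\phi''(z)\Bigr|^2,
\end{equation}
where $\phi,\phi',\phi''$ run over orthonormal bases of
$V_\pi,V_{\pi'},V_\sigma$. By Ichino's formula \cite{Ic}, this is
$$\frac{L(\frac12,\pi\times\pi'\times\sigma)}
{L(1,\pi,\Ad)L(1,\pi',\Ad)L(1,\sigma,\Ad)}$$
times a factor depending only on $D$ and on the components at $p$. For
$\cA\subset\cF_p$ put
$$\sigma*\cA=\{\pi'\in\cF_p\mid\Lambda(\pi,\pi',\sigma)\ne0
\text{ for some }\pi\in\cA\}.$$

\begin{theorem}\label{expansion}
There is an absolute constant $c>0$ such that the following holds for all
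primes $p\ge p_0(D)$.
\begin{enumerate}
\item Let $\sigma\in\cF_p$ be primitive, and let $\cA,\cB\subset\cF_p$ satisfy
$w(\cA)w(\cB)\ge p^{-2c}$. Then there are $\pi\in\cA$ and $\pi'\in\cB$ with
$\Lambda(\pi,\pi',\sigma)\ne0$, and therefore with
$L(\frac12,\pi\times\pi'\times\sigma)\ne0$.
\item There is a set $\cE_p\subset\cF_p$ with $w(\cE_p)\ll_D p^{-1/15}$ such
that
$$w(\sigma*\cA)\ge\min\bigl(p^cw(\cA),\,1-p^{-c}\bigr)$$
for every primitive $\sigma\notin\cE_p$ and every $\cA\subset\cF_p$. The set
$\cE_p$ is empty if $D$ has type number one, for instance if
$\Delta=2,3,5,7$ or $13$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{diameter}
There is an absolute constant $k$ with the following property for
$p\ge p_0(D)$. Let $\sigma_1,\dots,\sigma_k\in\cF_p\setminus\cE_p$ be
primitive, not necessarily distinct. Then any $\pi,\pi'\in\cF_p$ are joined by
a chain $\pi=\pi_0,\pi_1,\dots,\pi_k=\pi'$ in $\cF_p$ with
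$$L(\tfrac12,\pi_{i-1}\times\pi_i\times\sigma_i)\ne0\qquad(1\le i\le k).$$
Moreover every form in $\pi'$ is a finite sum of products
$\phi\phi_1\cdots\phi_k$ with $\phi\in\pi$ and $\phi_i\in\sigma_i$.
\end{corollary}

We deduce these statements from an asymptotic formula. For $n$ prime to
$\Delta p$ let $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$, and let $E_n$ be
$\psi(n)^{-1/2}$ times the Hecke operator of degree $\psi(n)$ attached to
$\mathrm{diag}(n,1)$. Denote its eigenvalue on $V_\pi$ by $e_n(\pi)$. For a
function $a$ on $\cF_p$ put
$$\|a\|^2=\sum_\pi w(\pi)|a(\pi)|^2,\qquad
\hat a(n)=\sum_\pi w(\pi)a(\pi)e_n(\pi).$$

\begin{theorem}\label{bilinear}
There is an absolute constant $\delta>0$ such that for all large $p$, every
primitive $\sigma\in\cF_p$, and all $a,b:\cF_p\to\mathbb{C}$,
\begin{multline*}
\sum_{\pi,\pi'\in\cF_p}w(\pi)w(\pi')a(\pi)b(\pi')\Lambda(\pi,\pi',\sigma)\\
=\sum_{\substack{n\le p^{1/10}\\(n,\Delta)=1}}
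\frac{e_n(\sigma)}{\psi(n)^{1/2}}\,\hat a(n)\hat b(n)
+O_D\bigl(p^{-\delta}\|a\|\,\|b\|\bigr).
\end{multline*}
\end{theorem}

In other words, the matrix of central values agrees in operator norm with a
short Dirichlet polynomial. A typical $L$-function here has conductor of size
$p^8$. Its approximate functional equation has length $p^4$, which is the
product of the sizes of the two families. At this length an optimal large sieve
inequality gives only the upper bound $p^\eps\|a\|\,\|b\|$, and so does the
Lindel\"of-type bound $\Lambda\ll p^\eps$ for each term. When $a$ and $b$ are
each supported at one point, Theorem \ref{bilinear} improves the trivial bound
$\Lambda\ll p^2$ by a power of $p$.

The left side of Theorem \ref{bilinear} is a sum over $\GG$ of a product of
three kernels. The kernel of $\sigma$ is a matrix coefficient of a large
representation of $\GG$, and we have no useful pointwise bound for it. We show
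instead that the square of the kernel of $a$, apart from an explicit main
term, puts little mass on cosets of proper subgroups. By the work of Helfgott
\cite{He} and Bourgain and Gamburd \cite{BG}, all such matrix coefficients are
small on average for a measure of this kind.

We now turn to earlier work. Explicit formulas for definite triple products
are due to Gross and Kudla \cite{GK} and to B\"ocherer and Schulze-Pillot
\cite{BSP}. Averages over a full family, with non-vanishing as a consequence,
were computed by Feigon and Whitehouse \cite{FW} and by Guan \cite{Gu}; see
also Reznikov \cite{Re} and, in higher rank, Nelson and Venkatesh \cite{NV}
and Wen \cite{We}. The families in these papers are defined by local
conditions. Power savings for individual triple products go back to Bernstein
and Reznikov \cite{BR} and Venkatesh \cite{Ve}. Theorem \ref{expansion} is an
automorphic counterpart of results of Sellke \cite{Se} and of Larsen, Shalev
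and Tiep \cite{LST} on tensor products for finite groups. Our amplifier is
modelled on that of Iwaniec and Sarnak \cite{IS}. The use of Hecke translates
to exclude concentration follows Rudnick and Sarnak \cite{RS}, Bourgain and
Lindenstrauss \cite{BL}, and Shem-Tov and Silberman \cite{STS}.

One expects $\Lambda(\pi,\pi',\sigma)\ne0$ for almost all pairs $(\pi,\pi')$.
We do not prove this. Nor do we treat imprimitive $\sigma$, indefinite $D$, or
non-split cubic algebras.

\section{Kernels commuting with the Hecke operators}

From now on $p$ is sufficiently large in terms of $D$, implied constants may
depend on $D$ and $\eps$, indices of Hecke operators are prime to $\Delta p$,
and
$$M=p^{1/10}.$$

Let $\cT=G(\A_f^p)/K^p$. This is the restricted product of the Bruhat--Tits
trees at the primes $\ell\nmid\Delta p$. A point $x\in\cT$ corresponds to a
maximal order $\cO_x$ which agrees with $\cO$ at $p$. Put
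$[x:y]=\prod_\ell\ell^{\,\mathrm{dist}(x_\ell,y_\ell)}$, so that $[x:z]$
divides $[x:y][y:z]$. Let $\Gamma=G(\Q)\cap K_p$, with reduction map
$\gamma\mapsto\bar\gamma\in\GG$. Since $G(\Q)$ is dense in $G(\Q_p)$,
$$X_p=\Gamma\backslash(\cT\times\GG),\qquad
(E_n\phi)(x,u)=\psi(n)^{-1/2}\sum_{[x:y]=n}\phi(y,u).$$
The set $\Gamma\backslash\cT$ is the set of types of maximal orders. We choose
representatives $x_1,\dots,x_t$ whose orders $\cO_1,\dots,\cO_t$ do not depend
on $p$. Their stabilisers $\Gamma_i$ are finite, and we put
$h=\sum_i|\Gamma_i|^{-1}$.

Scaling a representative of $\gamma\in\Gamma$ so that it is primitive in
$\cO_x$, we see that $\gamma$ is represented by an element
\begin{equation}\label{rep}
\alpha\in\cO_x\quad\text{with}\quad\Nrd\alpha=\Delta'\,[x:\gamma x]
\quad\text{for some }\Delta'\mid\Delta .
\end{equation}
If $\gamma\ne1$ and $\bar\gamma=1$, then $2\alpha-\tr\alpha$ is a nonzero
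element of $p\cO_x$ of norm at most $4\Nrd\alpha$. Hence
\begin{equation}\label{girth}
\gamma\ne1,\ \bar\gamma=1\quad\Longrightarrow\quad
[x:\gamma x]\ge p^2/4\Delta\quad\text{for all }x\in\cT .
\end{equation}
In particular $\Gamma$ acts freely on $\cT\times\GG$, and $N=h|\GG|$.

We use the Ramanujan bound in weight $2$, due to Eichler, Shimura and Igusa. It
says that the eigenvalue of $E_n$ is $O(n^\eps)$ on every infinite dimensional
automorphic representation of $G(\A)$ which is trivial at infinity and
unramified at the primes dividing $n$.

Let $\cH$ be the space of real matrices on $X_p\times X_p$ that commute with
the right action of $\GG$, with inner product
$\langle\xi,\eta\rangle=N^{-1}\sum_{z,z'}\xi(z,z')\eta(z,z')$. Write
$\xi(x,y,u)$ for the entry of $\xi$ at $((x,u),(y,1))$. Then $\cH$ is the space
of functions on $\cT\times\cT\times\GG$ satisfying
$$\xi(\gamma x,\gamma'y,\bar\gamma u\bar\gamma'^{-1})=\xi(x,y,u)
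\qquad(\gamma,\gamma'\in\Gamma),$$
and
\begin{equation}\label{inner}
\langle\xi,\eta\rangle=\frac1h\sum_{i,j}\frac1{|\Gamma_i||\Gamma_j|}
\sum_{u\in\GG}\xi(x_i,x_j,u)\eta(x_i,x_j,u).
\end{equation}
The product of matrices $E_m\xi E_{m'}$ is obtained by applying $E_m$ in the
variable $x$ and $E_{m'}$ in the variable $y$.

Let $k_\pi$ be the orthogonal projection onto $V_\pi$. It is real, because
$\pi$ is self-dual and occurs with multiplicity one. For a real function $a$ on
$\cF_p$ put
$$\xi_a=\sum_\pi a(\pi)k_\pi\in\cH .$$
Then $\|\xi_a\|=\|a\|$ and $\langle\xi_a,E_n\rangle=\hat a(n)$.

Call a triple $(x,y,u)$ \emph{near} if $u=\bar\gamma$ for some
$\gamma\in\Gamma$ with $[x:\gamma y]\le M$, and \emph{far} otherwise. By
\eqref{girth} such a $\gamma$ is unique. Therefore $(x,y)\mapsto(x,y,1)$
identifies the disjoint union of the sets
$$Y_n=\Gamma\backslash\{(x,y)\in\cT^2\mid[x:y]=n\},\qquad n\le M,$$
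with the set of orbits of near triples, and it preserves stabilisers. The set
$Y_n$ is the adelic quotient of $G$ of Eichler level $n$, and \eqref{inner}
restricts to a multiple of its invariant inner product. For $n\le M$ the matrix
$E_n$ is $\psi(n)^{-1/2}$ times the characteristic function of $Y_n$. These
$E_n$ are thus orthonormal, and so
\begin{equation}\label{bessel}
\sum_{n\le M}|\hat a(n)|^2\le\|a\|^2 .
\end{equation}
This extends at once to complex $a$. We obtain an orthogonal decomposition
$$\xi_a=\xi_a^{\rad}+\xi_a^{\osc}+\xi_a^{\far},\qquad
\xi_a^{\rad}=\sum_{n\le M}\hat a(n)E_n .$$
Here $\xi_a^{\far}$ is the restriction of $\xi_a$ to the far triples, and
$\xi_a^{\osc}$ is supported on the near triples and has mean zero on each
$Y_n$.

The following lemma is the only place where we use that $\xi_a$ commutes with
the Hecke operators.

\begin{lemma}\label{amplifier}
Let $\Delta<L<p/2$, $v\in\cH$ and $\theta,\theta'\ge0$. Suppose that
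\begin{equation}\label{hyp}
|\langle E_mvE_{m'},v\rangle|\ll L^\eps(mm')^{-1/4}\theta+\theta'
\end{equation}
for all $m,m'\le16L^4$ all of whose prime factors lie in $(L,2L]$. Then
$$\langle\xi_a,v\rangle^2\ll(L^{-1+\eps}\theta+\theta')\|a\|^2 .$$
\end{lemma}

\begin{proof}
Let $r\asymp L/\log L$ be the number of primes $\ell$ in $(L,2L]$. Consider the
self-adjoint operator
$$Z\eta=\sum_{L<\ell\le2L}
\bigl(E_\ell\,\eta\,E_\ell+E_{\ell^2}\,\eta\,E_{\ell^2}\bigr)$$
on $\cH$. The relation $E_\ell^2=1+(\ell/(\ell+1))^{1/2}E_{\ell^2}$ gives
$$e_\ell(\pi)^2+e_{\ell^2}(\pi)^2\ge e_\ell(\pi)^2+(e_\ell(\pi)^2-1)^2
\ge\tfrac34 .$$
So each $k_\pi$ is an eigenvector of $Z$ with eigenvalue at least $3r/4$. Hence
$\xi_a=Z\xi_{a'}$ with $\|a'\|\ll\|a\|/r$, and
$$\langle\xi_a,v\rangle^2\ll r^{-2}\|a\|^2\langle Z^2v,v\rangle .$$

Expand $Z^2$. The terms with two distinct primes are $O(r^2)$ expressions
$\langle E_mvE_m,v\rangle$ with $L^2\le m\le16L^4$. Each is
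$O(L^{-1+\eps}\theta+\theta')$. For $i,j\le2$ the product
$E_{\ell^i}E_{\ell^j}$ is a combination of $1,E_\ell,\dots,E_{\ell^4}$ with
bounded coefficients. The terms with a repeated prime therefore contribute
$O(r(L^\eps\theta+\theta'))$, and the lemma follows.
\end{proof}

\section{Non-concentration on subgroups}

The group $\GG$ acts on $\PP^1(\F_{p^2})$. For $s=1,2,3$, a \emph{coset of rank
$s$} will mean a set
$$C=\{u\in\GG\mid uP_1=Q_1,\ \dots,\ uP_s=Q_s\},$$
where the $P_\nu,Q_\nu$ lie in $\PP^1(\F_{p^2})$ and the $P_\nu$ are distinct.
A coset of rank $3$ has at most one element. This section is devoted to the
following result.

\begin{theorem}\label{nonconc}
For every real function $a$ on $\cF_p$ we have
\begin{equation}\label{oscbound}
\|\xi_a^{\osc}\|\ll M^{-1/3}\|a\| .
\end{equation}
Moreover, for all $i,j$ and every coset $C$ of rank $1$,
\begin{equation}\label{farbound}
\sum_{u\in C}\xi_a^{\far}(x_i,x_j,u)^2\ll p^{-1/14700}\|a\|^2 .
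\end{equation}
\end{theorem}

The proof needs two counting lemmas. Put
$$R_i(m)=\{\gamma\in\Gamma\mid[x_i:\gamma x_i]=m\},$$
a set with $O(\psi(m))$ elements. We use two standard bounds. An imaginary
quadratic field has $O(n^\eps)$ integers of norm dividing $n$, uniformly in the
field. A fixed definite ternary form represents $n$ in $O(n^{1/2+\eps})$ ways.
Note also that for $\alpha,\beta\in\cO_i$,
\begin{equation}\label{comm}
\Nrd(\alpha\beta-\beta\alpha)\le4\Nrd\alpha\,\Nrd\beta .
\end{equation}
If the reductions of $\alpha$ and $\beta$ in $M_2(\F_p)$ have a common
eigenvector over $\overline{\F}_p$, the left side is divisible by $p$. If in
addition the right side is less than $p$, then $\alpha$ and $\beta$ commute.

\begin{lemma}\label{stabiliser}
Let $m\le p^{1/5}$, and let $\Sigma\subset\PP^1(\F_{p^2})$ have one or two
elements. Then $\bar\gamma\Sigma=\Sigma$ for only $O(m^\eps)$ elements
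$\gamma\in R_i(m)$.
\end{lemma}

\begin{proof}
It is enough to count the $\gamma$ which induce the same permutation of
$\Sigma$ as a given $\gamma_0\in R_i(m)$. The elements $\gamma_0^{-1}\gamma$
fix $\Sigma$ pointwise. By \eqref{rep} they have representatives in $\cO_i$ of
norm dividing $\Delta m^2$. As $4\Delta^2m^4<p$, these representatives commute
with each other. So they are integers of a single imaginary quadratic field.
\end{proof}

\begin{lemma}\label{points}
Let $L=M^{1/25}$ and $m,m'\le16L^4$, and let $(x_i,x_j,u)$ be far. Then the
number of pairs $(\gamma,\gamma')\in R_i(m)\times R_j(m')$ with
$\bar\gamma u=u\bar\gamma'$ is $O(L^\eps(mm')^{1/4})$.
\end{lemma}

\begin{proof}
By \eqref{girth}, each member of such a pair determines the other. Lift $u$ to
$GL_2(\F_p)$, and take representatives $\alpha\in\cO_i$, $\alpha'\in\cO_j$ as
in \eqref{rep}. Then $\alpha u\equiv\lambda u\alpha'\pmod p$ with
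$\lambda\in\F_p^\times$, so $\tr\alpha\equiv\lambda\tr\alpha'$. Both traces are
$O(L^2)$. Hence either both vanish, or neither is divisible by $p$. The pairs
with vanishing traces number $O(\min(m,m')^{1/2+\eps})$, which is acceptable.

For each remaining pair put $\beta=(\tr\alpha')\alpha$ and
$\beta'=(\tr\alpha)\alpha'$, so that $\beta u\equiv u\beta'$. If the elements
$\alpha$ of these pairs all commute, there are $O(m^\eps)$ of them and we are
done.

Suppose that two of them, $\alpha_1$ and $\alpha_2$, do not commute. By
\eqref{comm} they have no common eigenvector modulo $p$, so their common
centraliser in $M_2(\F_p)$ consists of scalars. Consider the linear map
$$\cO_i\to(\cO_i\cO_j)^2,\qquad
g\mapsto(\beta_1g-g\beta_1',\ \beta_2g-g\beta_2').$$
In fixed bases it is an $8\times4$ integer matrix with entries $O(L^4)$. Its
kernel modulo $p$ is the line $\F_pu$. Choose three rows that are independent
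modulo $p$. Their signed $3\times3$ minors are the coordinates of an element
$g\in\cO_i$ which reduces to a nonzero multiple of $u$, and these coordinates
are $O(L^{12})$. Thus $g$ defines an element of $\Gamma$ with reduction $u$,
and
$$[x_i:gx_j]\le[x_i:gx_i][x_i:x_j]\ll\Nrd g\ll L^{24}.$$
For large $p$ this is at most $M$, contrary to the assumption that
$(x_i,x_j,u)$ is far.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonconc}]
We may assume $\|a\|=1$, and we write $\xi=\xi_a$.

For \eqref{oscbound} we apply Lemma \ref{amplifier} with $v=\xi^{\osc}$ and
$L=M$. Let $[x:y]=n\le M$. Then
$$(E_mvE_{m'})(x,y,1)=(\psi(m)\psi(m'))^{-1/2}
\sum_{[x:x']=m}\ \sum_{[y:y']=m'}v(x',y',1).$$
If a term is nonzero, there is $\gamma\in\Gamma$ with $\bar\gamma=1$ and
$[x':\gamma y']\le M$. Then $[y':\gamma y']\le mm'M^2\le256p$, so $\gamma=1$ by
\eqref{girth}, and $[x':y']\le M$. Every prime $\ell\mid mm'$ exceeds $M$, so
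$x_\ell=y_\ell$ and $x'_\ell=y'_\ell$ at these primes. This forces $m=m'$, and
in that case the sum is the operator $\psi(m)^{-1/2}E_m$ of the adelic quotient
$Y_n$ applied to $v$.

The reduced norm maps the local units of an Eichler order onto
$\Z_\ell^\times$, so the only character occurring in the functions on $Y_n$ is
the trivial one. As $v$ has mean zero on $Y_n$, the Ramanujan bound gives
\eqref{hyp} with $\theta=\|v\|^2$ and $\theta'=0$. Since
$\langle\xi,v\rangle=\|v\|^2$, we get $\|v\|^2\ll M^{-1+\eps}$, which proves
\eqref{oscbound}.

For \eqref{farbound}, let $\theta_s$ be the maximum of
$\sum_{u\in C}\xi^{\far}(x_i,x_j,u)^2$ over all $i,j$ and all cosets $C$ of
rank $s$. Fix $s$ and choose $i,j,C$ attaining it. Let $f(u)$ be
$\xi^{\far}(x_i,x_j,u)$ for $u\in C$, and $0$ otherwise. Define $v\in\cH$ by
$$v(x,y,u)=\sum_{\gamma x=x_i}\ \sum_{\gamma'y=x_j}
f(\bar\gamma u\bar\gamma'^{-1}).$$
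By \eqref{inner} we have
$\langle\eta,v\rangle=h^{-1}\sum_u\eta(x_i,x_j,u)f(u)$ for all $\eta\in\cH$.
Therefore $\langle\xi,v\rangle=\theta_s/h$, and
\begin{equation}\label{unfold}
\langle E_mvE_{m'},v\rangle=\frac{1}{h\sqrt{\psi(m)\psi(m')}}
\sum_{\substack{\gamma\in R_i(m)\\ \gamma'\in R_j(m')}}\
\sum_{u\in\GG}f(u)f(\bar\gamma u\bar\gamma'^{-1}).
\end{equation}
Each inner sum is at most $\theta_s$ in absolute value.

Let $s=3$. Unless $\theta_3=0$, the function $f$ is supported at a single $u$,
and $(x_i,x_j,u)$ is far. Lemma \ref{points} gives \eqref{hyp} with
$L=p^{1/250}$, $\theta=\theta_3$ and $\theta'=0$. Hence
$\theta_3^2\ll L^{-1+\eps}\theta_3$, and so $\theta_3\ll p^{-1/300}$.

Now let $s\le2$ and $\Delta<L\le p^{1/250}$. Let $\Sigma=\{P_\nu\}$ and
$\Sigma'=\{Q_\nu\}$ be the sets of points that define $C$. A nonzero term in
\eqref{unfold} requires
$$uP_\nu=Q_\nu\quad\text{and}\quad
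u\bar\gamma'^{-1}P_\nu=\bar\gamma^{-1}Q_\nu\qquad(\nu\le s).$$
If $\bar\gamma'\Sigma\ne\Sigma$, these conditions confine $u$ to a coset of rank
$s+1$, and they confine $\bar\gamma u\bar\gamma'^{-1}$ to another. By
Cauchy--Schwarz the inner sum is then at most $\theta_{s+1}$, and all such pairs
together contribute $O(L^4\theta_{s+1})$. If $\bar\gamma'\Sigma=\Sigma$, a
nonzero term also requires $\bar\gamma\Sigma'=\Sigma'$. By Lemma
\ref{stabiliser} there are $O(L^\eps)$ pairs of this kind.

So \eqref{hyp} holds with $\theta=\theta_s$ and $\theta'=L^4\theta_{s+1}$, and
Lemma \ref{amplifier} gives
$\theta_s^2\ll L^{-1+\eps}\theta_s+L^4\theta_{s+1}$. Therefore
$$\theta_s\ll L^{-1+\eps}+L^2\theta_{s+1}^{1/2}.$$
If $\theta_{s+1}\ll p^{-\eta}$ with $\eta\le1/300$, the choice $L=p^{\eta/6}$
yields $\theta_s\ll p^{-\eta/7}$. Thus $\theta_2\ll p^{-1/2100}$ and
$\theta_1\ll p^{-1/14700}$.
\end{proof}

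\section{Proof of the bilinear formula}

We recall the flattening theorem \cite[Proposition 2]{BG}, which rests on
Helfgott's product theorem \cite{He}. Norms are taken with respect to counting
measure.

\begin{theorem}[Bourgain--Gamburd]\label{flat}
For $0<\beta<3/4$ there is $\beta'>0$ such that the following holds for all
large $p$. Let $\nu$ be a symmetric probability measure on $SL_2(\F_p)$ with
$\|\nu\|_\infty<p^{-\beta}$ and $\|\nu\|_2>p^{-3/2+\beta}$. Assume that
$(\nu*\nu)(H)<p^{-\beta}$ for every proper subgroup $H$. Then
$\|\nu*\nu\|_2<p^{-\beta'}\|\nu\|_2$.
\end{theorem}

We combine it with the multiplicity argument of Sarnak and Xue \cite{SX}, as is
done in \cite{BG}.

\begin{lemma}\label{mixing}
For every $\eta>0$ there is $\eta'>0$ with the following property. Let $\mu$ be
a measure on $\GG$ of mass at most $1$, such that $\mu(C)\le p^{-\eta}$ for
every coset $C$ of rank $1$. Let $\tau$ be a unitary representation of $\GG$
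with no nonzero vector fixed by $SL_2(\F_p)$. Then for all unit vectors $v,v'$,
$$\sum_{u\in\GG}\mu(u)|\langle\tau(u)v,v'\rangle|^2\ll_\eta p^{-\eta'}.$$
\end{lemma}

\begin{proof}
Treat the two cosets of $PSL_2(\F_p)$ separately. After translating $\mu$ and
$v$, we may assume that $\mu$ is supported on $PSL_2(\F_p)$. We may also assume
that its mass exceeds $p^{-\eta/2}$. Normalise it and lift it to a probability
measure on $SL_2(\F_p)$, again called $\mu$.

By Dickson's classification, a proper subgroup of $SL_2(\F_p)$ lies in a Borel
subgroup, or normalises a torus, or has order at most $120$. So it has a
subgroup of index at most $120$ that fixes a point of $\PP^1(\F_{p^2})$. Every
coset of a proper subgroup therefore has mass at most $120p^{-\eta/2}$. Let
$\check\mu(g)=\mu(g^{-1})$. The same bound holds for the symmetric measures
$\nu_J=(\check\mu*\mu)^{*2^J}$.

Apply Theorem \ref{flat} repeatedly with $\beta=\min(\eta/3,1/4)$. This gives
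$\|\nu_J\|_2\le p^{-5/4}$ for some $J$ bounded in terms of $\eta$. A nontrivial
irreducible representation $\rho$ of $SL_2(\F_p)$ has dimension at least
$(p-1)/2$, so Plancherel's formula gives
$$\tfrac{p-1}{2}\,\|\rho(\mu)\|^{2^{J+2}}\le p^3\|\nu_J\|_2^2\le p^{1/2}.$$
Thus $\|\rho(\mu)\|\ll p^{-\eta'}$ for some $\eta'>0$ depending only on $\eta$.

Let $\Pi,\Pi'$ be the orthogonal projections onto the lines of $v,v'$. The sum
to be estimated is the Hilbert--Schmidt inner product of
$\sum_u\mu(u)\tau(u)\Pi\tau(u)^{-1}$ with $\Pi'$. By the bound just proved it is
at most $\|\Pi_0\|_{\mathrm{HS}}+O(p^{-\eta'})$, where $\Pi_0$ is the average of
the conjugates of $\Pi$ under $SL_2(\F_p)$. The operator $\Pi_0$ is positive of
trace $1$, and its eigenspaces have dimension at least $(p-1)/2$. Hence
$\|\Pi_0\|_{\mathrm{HS}}^2\le2/(p-1)$. The lemma follows after decreasing
$\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
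We may take $a,b$ real with $\|a\|=\|b\|=1$. Put
$\kappa_\sigma=(N/d_\sigma)k_\sigma$. Expanding the square in \eqref{Lambda}
gives
\begin{equation}\label{kernels}
\Lambda(\pi,\pi',\sigma)=\frac{N}{d_\pi d_{\pi'}}
\sum_{z,z'}k_\pi(z,z')k_{\pi'}(z,z')\kappa_\sigma(z,z').
\end{equation}
So the sum in the theorem is $\langle\kappa_\sigma\cdot\xi_a,\xi_b\rangle$,
where the dot denotes the entrywise product.

The function $\kappa_\sigma(z,z)$ is nonnegative, has mean $1$, and is constant
on the $\GG$-orbits, each of which has $\gg N$ points. It is therefore bounded.
As $\kappa_\sigma$ is positive semidefinite, all its entries are $O(1)$.

By \eqref{oscbound}, the near triples contribute
$$\langle\kappa_\sigma\cdot\xi_a^{\rad},\xi_b^{\rad}\rangle+O(M^{-1/3}).$$
The $E_n$ with $n\le M$ have disjoint supports, and
$$\langle\kappa_\sigma\cdot E_n,E_n\rangle
=\psi(n)^{-1/2}\langle\kappa_\sigma,E_n\rangle=\psi(n)^{-1/2}e_n(\sigma).$$
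This gives the main term.

The far triples contribute at most $\|\kappa_\sigma\cdot\xi_a^{\far}\|$. Let
$\tau$ be the representation of $\GG$ on $V_\sigma$. If $\tau$ had a nonzero
$SL_2(\F_p)$-fixed vector, then $K_p$ would act on some line in $\sigma_p$
through a character of the determinant, and a twist of $\sigma_p$ would be
unramified. So there is no such vector. Let $v_i$ be $(N/d_\sigma)^{1/2}$ times
the projection to $V_\sigma$ of the characteristic function of the point
$(x_i,1)$. Then $\|v_i\|\ll1$ and
$$\kappa_\sigma(x_i,x_j,u)=\langle\tau(u)v_j,v_i\rangle .$$
By \eqref{inner} and \eqref{farbound}, a fixed positive multiple of
$u\mapsto\xi_a^{\far}(x_i,x_j,u)^2$ satisfies the hypotheses of Lemma
\ref{mixing} with $\eta=1/15000$. Summing over $i,j$ we find
$\|\kappa_\sigma\cdot\xi_a^{\far}\|^2\ll p^{-\eta'}$. The theorem follows with
$\delta=\min(\eta'/2,1/60)$.
\end{proof}

\section{Consequences for non-vanishing}

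For sparse sets the main term of Theorem \ref{bilinear} has no evident lower
bound, so we first remove its Euler factors by a mollifier. Fix a primitive
$\sigma$. For a function $F$ on $\cF_p\times\cF_p$ put
$$\|F\|_{\mathrm{op}}=\sup_{\|a\|,\|b\|\le1}
\Bigl|\sum_{\pi,\pi'}w(\pi)w(\pi')a(\pi)b(\pi')F(\pi,\pi')\Bigr| .$$
Multiplying $F$ by $f(\pi)g(\pi')$ increases this norm by a factor of at most
$\|f\|_\infty\|g\|_\infty$. We regard $\Lambda=\Lambda(\cdot,\cdot,\sigma)$ as a
function on $\cF_p\times\cF_p$. Products of such functions are pointwise, and
$1$ is the constant function.

\begin{lemma}\label{mollifier}
There is a function $R$ on $\cF_p\times\cF_p$ with
$\|R\Lambda-1\|_{\mathrm{op}}\ll p^{-\delta/9}$.
\end{lemma}

\begin{proof}
Put $t_n(\pi,\pi')=\psi(n)^{-1/2}e_n(\pi)e_n(\pi')e_n(\sigma)$. This is
multiplicative in $n$. By the Ramanujan bound, multiplication by $t_n$ costs a
factor $O(n^{-1/3})$. The Ramanujan bound and \eqref{bessel} also give
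\begin{equation}\label{diagonal}
\Bigl\|\sum_{n\le M}c_nt_n\Bigr\|_{\mathrm{op}}
\ll\max_{n\le M}|c_n|\,n^{-1/3}
\end{equation}
for any coefficients $c_n$.

The sum $I_\ell=\sum_{j\ge0}t_{\ell^j}$ is the integral over $PGL_2(\Q_\ell)$ of
the product of the spherical functions of $\pi_\ell,\pi'_\ell,\sigma_\ell$. The
unramified computation in \cite[\S2]{Ic} evaluates it as
$$I_\ell=\frac{\zeta_\ell(2)^2L_\ell(\frac12,\pi\times\pi'\times\sigma)}
{L_\ell(1,\pi,\Ad)L_\ell(1,\pi',\Ad)L_\ell(1,\sigma,\Ad)} .$$
The Satake parameters have absolute value $1$. Multiplying out the eight
factors of $L_\ell(\frac12,\pi\times\pi'\times\sigma)^{-1}$, we write
$I_\ell^{-1}$ as a sum of $2^8$ products $f(\pi)g(\pi')$ with $f,g$ absolutely
bounded. For squarefree $m$ put
$$I_m=\prod_{\ell\mid m}I_\ell,\qquad J_m=\prod_{\ell\mid m}(I_\ell-1),\qquad
R_m=\prod_{\ell\mid m}(I_\ell^{-1}-1)=\mu(m)J_m/I_m,$$
where $\mu$ now denotes the M\"obius function. Multiplication by $R_m$ costs a
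factor $O(m^\eps)$.

Let $S_m(y)=\sum_{n\le y,\,(n,m)=1}t_n$. Then
$$\sum_{n\le M}t_n=\sum_{q\mid m^\infty}t_qS_m(M/q),\qquad
\sum_{n\le M,\ m\mid n}t_n=\sum_{m\mid q\mid m^\infty}t_qS_m(M/q).$$
By \eqref{diagonal} we have
$\|S_m(M)-S_m(M/q)\|_{\mathrm{op}}\ll(q/M)^{1/6}$ for every $q\ge1$. Also
$\sum_{q\mid m^\infty}q^{-1/6}\ll m^\eps$. So the two sums above are
$I_mS_m(M)$ and $J_mS_m(M)$ respectively, up to errors of norm
$O(m^\eps M^{-1/6})$. Since $M^{-1/6}\le p^{-\delta}$, Theorem \ref{bilinear}
now gives
$$\Bigl\|R_m\Lambda-\mu(m)\sum_{n\le M,\ m\mid n}t_n\Bigr\|_{\mathrm{op}}
\ll m^\eps p^{-\delta}.$$

Let $R$ be the sum of the $R_m$ over squarefree $m\le U$ prime to $\Delta$. The
coefficient $\sum_{m\mid n,\,m\le U}\mu(m)$ is $1$ for $n=1$, vanishes for
$1<n\le U$, and is $O(n^\eps)$ for all $n$. By \eqref{diagonal},
$$\|R\Lambda-1\|_{\mathrm{op}}\ll U^{-1/4}+U^2p^{-\delta}.$$
We take $U=p^{4\delta/9}$.
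\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
Put $c=\delta/20$. Suppose that $\Lambda$ vanishes on $\cA\times\cB$. Testing
Lemma \ref{mollifier} against the characteristic functions of $\cA$ and $\cB$
gives $w(\cA)w(\cB)\ll p^{-\delta/9}(w(\cA)w(\cB))^{1/2}$. For large $p$ it
follows that
\begin{equation}\label{block}
w(\cA)w(\cB)<p^{-4c}.
\end{equation}
This proves (1).

For (2), let $\cE_{p,i}$ be the set of $\sigma\in\cF_p$ with
$\kappa_\sigma(x_i,x_i,1)<1/2$, and let $\cE_p=\bigcup_i\cE_{p,i}$. If $D$ has
type number one, then $\GG$ is transitive on $X_p$. In that case
$\kappa_\sigma(z,z)=1$ for all $z$, and $\cE_p$ is empty. In general, let $a$ be
the characteristic function of $\cE_{p,i}$. Then
$\xi_a(x_i,x_i,1)\le\frac12w(\cE_{p,i})$, whereas
$\xi_a^{\rad}(x_i,x_i,1)=w(\cE_{p,i})$. So \eqref{oscbound} gives
$w(\cE_{p,i})\ll M^{-1/3}w(\cE_{p,i})^{1/2}$, and hence
$w(\cE_p)\ll p^{-1/15}$.

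Now let $\sigma\notin\cE_p$ be primitive. If $w(\cA)\ge p^{-2c}$, apply
\eqref{block} with $\cB$ the complement of $\sigma*\cA$. This gives
$$w(\sigma*\cA)\ge1-p^{-2c}-O(p^{-3})\ge1-p^{-c}.$$

Suppose then that $0<w(\cA)<p^{-2c}$. The $k_{\pi'}$ add up to the identity
matrix, apart from at most two projections onto characters, whose entries have
absolute value $1/N$. By \eqref{kernels} and Cauchy--Schwarz,
$$\sum_{\pi'}w(\pi')\Lambda(\pi,\pi',\sigma)
\ge\frac1{d_\pi}\sum_zk_\pi(z,z)\kappa_\sigma(z,z)
-\frac{2}{(d_\pi d_\sigma)^{1/2}}\ge\frac13$$
for every $\pi\in\cF_p$. The function
$f(\pi')=\sum_{\pi\in\cA}w(\pi)\Lambda(\pi,\pi',\sigma)$ is supported on
$\sigma*\cA$, so
$$\tfrac13w(\cA)\le\sum_{\pi'}w(\pi')f(\pi')\le w(\sigma*\cA)^{1/2}\|f\| .$$
Apply Theorem \ref{bilinear} with $b=f$ and with $a$ the characteristic function
of $\cA$, for which $\hat a(n)\ll n^\eps w(\cA)$. Using \eqref{bessel} for $b$,
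we get
$$\|f\|\ll p^\eps w(\cA)+p^{-\delta}w(\cA)^{1/2}.$$
Hence $w(\sigma*\cA)\gg\min(p^{-2\eps},p^{2\delta}w(\cA))$. With $\eps=c/4$ and
$p$ large, this is at least $p^cw(\cA)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diameter}]
Let $k=2j$ with $j=\lceil2/c\rceil+1$. A single representation has measure
$\gg p^{-2}$. By Theorem \ref{expansion}(2), both of the sets
$$\sigma_j*(\cdots*(\sigma_1*\{\pi\})),\qquad
\sigma_{j+1}*(\cdots*(\sigma_k*\{\pi'\}))$$
have measure at least $1-p^{-c}$, so they meet. As $\Lambda$ is symmetric, this
gives a chain from $\pi$ to $\pi'$ with $\Lambda(\pi_{i-1},\pi_i,\sigma_i)\ne0$
for all $i$. The central values are then nonzero by \cite{HK}.

The products of forms in $\pi_{i-1}$ with forms in $\sigma_i$ span a
$G(\A)$-stable space which is not orthogonal to $\overline{\pi_i}=\pi_i$. By
multiplicity one this space contains $\pi_i$. The last assertion follows by
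induction on $i$.
\end{proof}

\end{document}
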